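\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ima}{Im}

\begin{document}

\title[Mott's law at every small frequency]{Mott's law for the conductivity of the Anderson model on $\Z^d$ at every small frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

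\begin{abstract}
We prove that the zero-temperature ac-conductivity of the Anderson model on $\Z^d$, $d\ge2$, averaged over $[0,\nu]$, lies between $c\,\nu^2(\log\frac1\nu)^{d+1}$ and $\nu^2(\log\frac1\nu)^{d+1}(\log\log\frac1\nu)^{C}$ for all small $\nu$. The Fermi energy may be any point of the region of complete localization at which the density of states is positive. This confirms the exponent $d+1$ predicted by Mott. Klein, Lenoble, and M\"uller had proved an upper bound with exponent $d+2$. The main step shows that each level set of the Green's function has, in expectation and up to logarithms, the size of a hypersurface. It is proved by removing slabs from the random medium.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: Resonant pairs and the ac-conductivity}\label{sec:intro}

The Anderson model describes an electron in a disordered solid. It is the random Schr\"odinger operator
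\begin{equation}\label{eq:model}
(H_\omega\psi)(x)=\sum_{y\sim x}\psi(y)+\omega_x\psi(x)
\end{equation}
on $\ell^2(\Z^d)$. Here $y\sim x$ means that $x$ and $y$ are nearest neighbors, and the coupling constants $\omega_x$ are independent with a common density $\rho$. We write $G(x,y;\zeta)$ for the kernel of $(H_\omega-\zeta)^{-1}$ and $|x|$ for the maximum norm. An energy belongs to the \emph{region of complete localization} $\Xi^{\rm CL}$ if it has a neighborhood $I$ such that, for some $s\in(0,1)$ and $C,\mu_0>0$,
\begin{equation}\label{eq:fm}
\E\{|G(x,y;E+i\eta)|^s\}\le Ce^{-\mu_0|x-y|},\qquad E\in I,\ \eta\ne0,\ x,y\in\Z^d .
\end{equation}
This holds at all energies when the disorder is large, and near the spectral edges for any disorder \cite{AM,ASFH}.

In $\Xi^{\rm CL}$ the local eigenvalue statistics are Poisson. Minami \cite{Min} proved this for \eqref{eq:model}. Hislop, Kirsch, and Krishna \cite{HKK} obtained the corresponding theorem for random point interactions, and Dietlein and Elgart \cite{DE} for continuum models at low energy. These results say that two nearby eigenvalues typically belong to eigenfunctions that do not feel each other. The absorption of a slowly oscillating electric field is caused by the exceptional, resonant pairs. It therefore probes what the Poisson limit leaves out.

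Let $v=i[H_\omega,X_1]$ be the velocity in the first coordinate direction. The velocity correlation measure $\Phi$ is the finite positive measure on $\R^2$ with
\[
\Phi(f\otimes g):=\int f(E)g(E')\,\Phi(dE,dE')=\E\{\langle\delta_0,f(H_\omega)\,v\,g(H_\omega)\,v\,\delta_0\rangle\}.
\]
By the Kubo formula, as derived in \cite[section 3]{KLM}, the in-phase conductivity at zero temperature and Fermi energy $E_F$, averaged over the frequencies in $[0,\nu]$, is
\begin{equation}\label{eq:kubo}
\overline\sigma(\nu)=\frac{\pi}{\nu}\int_{\{E'\le E_F<E\le E'+\nu\}}\frac{\Phi(dE,dE')}{E-E'} .
\end{equation}

Mott \cite{Mott} predicted that $\overline\sigma(\nu)$ is of order $\nu^2(\log\frac1\nu)^{d+1}$ as $\nu\downarrow0$. Berezinskii \cite{Ber} found this law by a diagrammatic calculation for weak disorder in one dimension. Kirsch, Lenoble, and Pastur \cite{KLP} gave a detailed heuristic derivation in all dimensions. Klein, Lenoble, and M\"uller \cite{KLM} used the Minami estimate to prove
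\begin{equation}\label{eq:klm}
\overline\sigma(\nu)\le C\nu^2(\log\tfrac1\nu)^{d+2}.
\end{equation}
They traced the extra logarithm to Mott's assumption that the partner of a given eigenfunction lies in a thin shell of radius about $\log\frac1\nu$, rather than anywhere in the ball. They questioned this assumption and gave arguments in support of the exponent $d+2$. To our knowledge, \eqref{eq:klm} has remained the best published bound for $d\ge2$, and no lower bound has been published.

In this paper we show that Mott's exponent is the correct one. We use two hypotheses, the second only for the lower bound.

\begin{description}
\item[{[H1]}] The $\omega_x$ are iid with a bounded, compactly supported density $\rho$, and $E_F\in\Xi^{\rm CL}$.
\item[{[H2]}] The function $\rho$ is continuous at Lebesgue almost every point, and the density of states
$n(E_F):=\lim_{\eta\downarrow0}\pi^{-1}\E\{\Ima G(0,0;E_F+i\eta)\}$ is positive.
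\end{description}
The limit in [H2] exists by Lemma \ref{lem:dos}.

\begin{theorem}\label{thm:main}
Assume {\rm[H1]}. There are constants $C,c,\nu_0>0$ such that the following holds for every $0<\nu<\nu_0$.
\begin{enumerate}
\item[(i)] In every dimension $d\ge1$,
\[
\overline\sigma(\nu)\le\nu^2\left(\log\tfrac1\nu\right)^{d+1}\left(\log\log\tfrac1\nu\right)^{C}.
\]
\item[(ii)] If $d\ge2$ and {\rm[H2]} holds, then
\[
\overline\sigma(\nu)\ge c\,\nu^2\left(\log\tfrac1\nu\right)^{d+1}.
\]
\end{enumerate}
Under the hypotheses of {\rm(ii)}, therefore, $\overline\sigma(\nu)=\nu^2(\log\frac1\nu)^{d+1+o(1)}$ as $\nu\downarrow0$.
\end{theorem}

If $\rho$ is the uniform density on $[-\lambda,\lambda]$, the density of states is bounded below on compact subsets of $(-2d-\lambda,2d+\lambda)$ \cite{Weg,HM}. For large $\lambda$, both bounds thus hold at every Fermi energy in the interior of the spectrum. We do not remove the power of $\log\log\frac1\nu$ in (i), and we do not obtain an asymptotic constant. We treat only the lattice model.

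The proof has two parts. Put $R=\log\frac1\nu$ and $T(x,y)=-\log|G(x,y;E_F)|$. The first part is an average over two coupling constants. Like the Minami estimates of \cite{Min,HKK}, it rests on the fact that each coupling constant is a rank-one perturbation. It makes the two-level picture of \cite{Mott,KLP} rigorous: $\overline\sigma(\nu)$ is roughly $\nu^2R^2$ times the expected number of sites $y$ with $T(0,y)\approx R$. The bound \eqref{eq:klm} corresponds to the trivial count $R^d$, and Mott's law to $R^{d-1}$.

The second part is this count, which is needed at every level $R$. The function $T$ behaves like a passage time in first-passage percolation, where the same question is delicate. Damron, Hanson, and Lam \cite{DHL} obtain the order $R^{d-1}$ for most $R$. Their bound for all $R$ loses a power of $\log R$ and assumes that the limit shape has positive curvature, which is unproved. We have no information of this kind on the shape. Instead, we cut a slab out of the medium and close the gap by a translation. This preserves the law of $\omega$. If the translation is parallel to the direction in which a geodesic crosses the slab, then $T$ decreases by a definite amount. Among roughly $R$ media coupled in this way, at most one can then have $T\approx R$. The crossing direction depends on the scale at which the geodesic is viewed. By a variational inequality of Bourgain \cite{Bou}, it changes only a bounded number of times as the scale varies.

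Several ingredients have precedents. Approximate multiplicativity of the Green's function is used on trees in \cite{AW}. The norm in section \ref{sec:metric} is the analogue of the Lyapunov norm for nonnegative potentials \cite{Zer}. Our concentration argument follows Talagrand's treatment of first-passage percolation \cite{Tal}. The effect of a single layer on passage times is studied in connection with their monotonicity in \cite{Gou}. Bounding a probability by exhibiting a long chain of mutually exclusive events is in the spirit of the Sperner argument of \cite{BK}.

\subsection{Contents of the paper}
Section \ref{sec:green} collects upper and lower bounds on the Green's function at $E_F$. In section \ref{sec:finite} we reduce the conductivity to two counting problems. Section \ref{sec:metric} shows that $T$ is approximately a geodesic metric and is close to a norm. The main estimate, the upper bound on level sets, is proved in section \ref{sec:upper}, and the lower bound in section \ref{sec:lower}. We deduce Theorem \ref{thm:main} in section \ref{sec:conclusion}. A percolation lemma is proved in section \ref{sec:perc}.

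\section{The Green's function at the Fermi energy}\label{sec:green}

We assume [H1] throughout and translate $\rho$ so that $E_F=0$. Configurations take values in $\supp\rho$, so $\|H_\omega\|\le C_H$ for a constant $C_H$. We write $\Lambda_r=\{x\in\Z^d:|x|\le r\}$. Constants $C,c>0$ may change from line to line and never depend on $\nu$ or $R$.

\subsection{Standard estimates}
Let $G_\Lambda(\zeta)$ be the resolvent of the restriction $H_\Lambda$ of $H_\omega$ to a set $\Lambda$, or of the periodic operator on a cube $\Lambda$. We use the a priori bound \cite{AM} and, for finite $\Lambda$, the Wegner estimate \cite{Weg}:
\begin{equation}\label{eq:wegner}
\E\{|G_\Lambda(x,y;\zeta)|^{1/2}\}\le C\quad(\zeta\notin\R),\qquad
\Pp\{\|G_\Lambda(E)\|\ge M\}\le C|\Lambda|/M\quad(E\in\R).
\end{equation}
We also use Minami's lemma \cite{Min,GV}. For finite $\Lambda$, $x\ne y$, $\Ima\zeta>0$, and all values of the other coupling constants,
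\begin{equation}\label{eq:minami}
\iint\det\big[\Ima G_\Lambda(i,j;\zeta)\big]_{i,j\in\{x,y\}}\,\rho(\omega_x)\rho(\omega_y)\,d\omega_x\,d\omega_y\le\pi^2\|\rho\|_\infty^2 .
\end{equation}

Call $\omega$ \emph{admissible} if every $\delta_x$ lies in the range of $H_\omega$. Then $H_\omega$ is injective, and $G\delta_x:=H_\omega^{-1}\delta_x$ defines a real symmetric kernel $G(x,y)$ with $\|G\delta_x\|\ge1/C_H$. As in \cite{SW}, the norm $\|G(i\eta)\delta_x\|$ increases as $\eta\downarrow0$, and its $s$th power is at most $\sum_y|G(x,y;i\eta)|^s$. By \eqref{eq:fm}, almost every $\omega$ is admissible, $G(i\eta)\delta_x\to G\delta_x$, and \eqref{eq:fm} holds for $G(x,y)$. If $\omega_z$ is replaced by $\omega_z+t$, where $1+tG(z,z)\ne0$, the configuration stays admissible and its Green's function is
\begin{equation}\label{eq:rankone}
G^t(x,y)=G(x,y)-\frac{t}{1+tG(z,z)}\,G(x,z)G(z,y).
\end{equation}
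Let $\Lambda\ni x$ be a cube, and let $\chi_\partial$ be the indicator of the sites that lie outside $\Lambda$ or have a neighbor outside $\Lambda$. Applying $H_\Lambda-\zeta$ to $\chi_\Lambda G(\zeta)\delta_x$ gives, for either boundary condition,
\begin{equation}\label{eq:trunc}
\|G_\Lambda(\zeta)\delta_x-G(\zeta)\delta_x\|\le C\big(1+\|G_\Lambda(\zeta)\|\big)\,\|\chi_\partial G(\zeta)\delta_x\| .
\end{equation}

\subsection{Lower bounds}
Destructive interference is controlled by averaging over one coupling constant.

\begin{lemma}\label{lem:lower}
For $0<\eps<1$ and $x,y,z\in\Z^d$,
\begin{gather}
\Pp\{|G(x,y)|<\eps\}\le C\eps^c\quad\text{if $x=y$ or $x\sim y$},\label{eq:low1}\\
\Pp\{|G(x,y)|<\eps\,|G(x,z)G(z,y)|\}\le C\eps^c.\label{eq:low2}
\end{gather}
\end{lemma}

\begin{proof}
1. It suffices to prove the bounds at energy $i\eta$, uniformly in $0<\eta\le1$. For $z\in\Lambda$, the Schur complement formula gives
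\[
G_\Lambda(z,z)=\frac1{\omega_z-a},\qquad G_\Lambda(x,y)=G_{\Lambda\setminus z}(x,y)+\beta\,G_\Lambda(z,z),
\]
where $a$ and $\beta=G_\Lambda(x,z)G_\Lambda(z,y)/G_\Lambda(z,z)^2$ do not depend on $\omega_z$. The term $G_{\Lambda\setminus z}(x,y)$ is zero if $z\in\{x,y\}$. Since $a-i\eta$ is a sum of at most $4d^2$ entries of $G_{\Lambda\setminus z}$, the a priori bound gives
\begin{equation}\label{eq:diag}
\Pp\{|G_\Lambda(z,z)|<\eps\}\le C\eps^{1/2}.
\end{equation}
This argument applies to the periodic operator as well.

\noindent
2. Let $x\sim y$ and $z\notin\{x,y\}$. The ratio $G_\Lambda(x,y)/G_\Lambda(z,z)$ is affine in $\omega_z$ with slope $G_{\Lambda\setminus z}(x,y)$. With \eqref{eq:diag}, this gives
\[
\Pp\{|G_\Lambda(x,y)|<\eps^2|G_{\Lambda\setminus z}(x,y)|\}\le C\eps^{1/2}.
\]
Remove one at a time the at most $4d$ sites adjacent to $\{x,y\}$. The Green's function that remains has modulus $|(\omega_x-i\eta)(\omega_y-i\eta)-1|^{-1}\ge c$. This proves \eqref{eq:low1}.

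\noindent
3. For \eqref{eq:low2} we may assume $\beta\ne0$ and $\eps\le1/4$. Put $w=\omega_z-a$. Then $G(x,y)/(G(x,z)G(z,y))=w(1+\kappa w)$, with $\kappa$ independent of $\omega_z$. Outside an event of probability $C\eps^{1/8}$ we have $\eps^{1/2}\le|w|\le\eps^{-1/4}$. If also $|w(1+\kappa w)|<\eps$, then $|1+\kappa w|<\eps^{1/2}$. This forces $|\kappa|\ge\eps^{1/4}/2$ and confines $\omega_z$ to an interval of length $4\eps^{1/4}$.
\end{proof}

In particular, almost surely no $G(x,y)$ vanishes. We define
\[
T(x,y):=-\log|G(x,y)|,\qquad \mu:=\mu_0/(2s).
\]
For $r,\Theta\ge1$, let $\cG(r,\Theta)$ be the set of admissible $\omega$ such that, for all $x,y,z\in\Lambda_r$ and $w\in\Z^d$,
\begin{align}
|G(x,w)|&\le e^{\Theta-\mu|x-w|},\label{eq:G1}\\
T(x,y)&\le\Theta\quad\text{if $x=y$ or $x\sim y$},\label{eq:G2}\\
T(x,y)&\le T(x,z)+T(z,y)+\Theta.\label{eq:G3}
\end{align}
By \eqref{eq:fm} and Lemma \ref{lem:lower},
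\begin{equation}\label{eq:Gprob}
\Pp\{\cG(r,\Theta)^c\}\le Cr^{3d}e^{-c\Theta}.
\end{equation}
On $\cG(r,\Theta)$ we have
\begin{equation}\label{eq:crude}
\mu|x-y|-\Theta\le T(x,y)\le2\Theta(d|x-y|+1),\qquad x,y\in\Lambda_r .
\end{equation}
All of this holds, with the same constants, at every real energy near $0$.

\subsection{The density of states}
Define
\begin{equation}\label{eq:atau}
a_x:=\omega_x-\frac1{G(x,x)},\qquad \tau_y:=\frac{|G(0,y)|}{\|G\delta_0\|\,\|G\delta_y\|}.
\end{equation}
The number $a_x$ is the value of $\omega_x$ that creates an eigenvalue at $0$. The number $\tau_y$ will be the tunneling amplitude between the states created in this way at $0$ and at $y$.

\begin{lemma}\label{lem:dos}
If $\rho$ is continuous almost everywhere, then $n(0)$ exists and equals $\E\{\rho(a_0)\}$. Under {\rm[H2]} there are $\alpha\in\R$ and $\varrho>0$ such that $\rho\ge\varrho$ on $[\alpha-5\varrho,\alpha+5\varrho]$ and $\Pp\{|a_0-\alpha|\le\varrho\}>0$.
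\end{lemma}

\begin{proof}
Let $z\sim0$. By \eqref{eq:rankone} and $G(0,z)\ne0$, $a_0$ is a nonconstant fractional linear function of $\omega_z$. Its law is therefore absolutely continuous, and almost surely $\rho$ is continuous at $a_0$. Write $G(0,0;i\eta)=(\omega_0-a(\eta))^{-1}$. The average of $\pi^{-1}\Ima G(0,0;i\eta)$ over $\omega_0$ is the Poisson integral of $\rho$ at the point $a(\eta)$ of the upper half-plane, and $a(\eta)\to a_0$ almost surely. Bounded convergence gives the first claim. If $n(0)>0$, then $\rho$ is continuous and positive at some point $\alpha$ of the support of the law of $a_0$.
\end{proof}

\section{Finite-volume estimates: Reduction to resonant pairs}\label{sec:finite}

For small $\nu$ we set
\begin{equation}\label{eq:scales}
R=\log\tfrac1\nu,\qquad\Theta=(\log R)^2,\qquad M=e^\Theta,\qquad\ell=\Theta^2,
\end{equation}
and we choose an odd integer $L$ with $|L-R\log R|\le1$. In this section $\eps$ stands for a bound of the form $e^{-c\ell}$. It absorbs fixed powers of $R$ and $M$, and $\nu=O(\eps)$. Note also that $e^{-cL}$ is smaller than every power of $\nu$. Define
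\[
\cN(R):=\sum_{|y|\le R^2}\Pp\{|T(0,y)-R|\le7\Theta\}
\]
and, under [H2] and for $0<\theta<1$, the events
\[
\cA_y(\theta):=\{|a_0-\alpha|\le4\varrho,\ |a_y-\alpha|\le4\varrho,\ \theta\nu\le\tau_y\le\nu\}.
\]

\begin{prop}\label{prop:reduction}
For small $\nu$,
\begin{equation}\label{eq:redup}
\Phi([-\nu,\nu]^2)\le C\nu^4L^2\big(\ell^d+\cN(R)\big).
\end{equation}
Under {\rm[H2]}, for each $\theta$ there is $c_\theta>0$ such that, for small $\nu$,
\begin{equation}\label{eq:redlow}
\Phi([\nu,8\nu]\times[-8\nu,-\nu])\ge c_\theta\,\nu^4R^2\Big(\sum_{\theta R\le|y|\le R/\theta}\Pp\{\cA_y(\theta)\}-1\Big).
\end{equation}
\end{prop}

\subsection{Passage to a torus}
Regard $\Lambda=\Lambda_{(L-1)/2}$ as a torus. Let $H_L$, $G_L$, and $v_L$ be the periodic Hamiltonian, its resolvent, and the periodic version of $v$. Almost surely the eigenvalues $E_n$ of $H_L$ are simple, since the discriminant is a nonzero polynomial in $\omega$. Choose real normalized eigenvectors $\phi_n$, and put
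\[
v_{nm}=\langle\phi_n,v_L\phi_m\rangle,\qquad D_{nm}(y)=\phi_n(0)\phi_m(y)-\phi_n(y)\phi_m(0).
\]

\begin{lemma}\label{lem:torus}
Fix $f_0,g_0\in C_c^\infty(\R)$, and let $f=f_0(\cdot/\nu)$, $g=g_0(\cdot/\nu)$. Then
\begin{equation}\label{eq:torus}
\Phi(f\otimes g)=\frac12\sum_{y\in\Lambda\setminus\{0\}}\E\Big\{\sum_{n\ne m}f(E_n)g(E_m)\,|v_{nm}|^2D_{nm}(y)^2\Big\}+O(\nu^{10}).
\end{equation}
\end{lemma}

\begin{proof}
As in \cite{KLM}, we use the Helffer--Sj\"ostrand formula. Take an almost analytic extension $\tilde f$ supported in $|\zeta|\le C\nu$ with $|\bar\partial\tilde f|\le C\nu^{-3}|\Ima\zeta|^2$. For $|x|\le1$, \eqref{eq:fm} gives $\E\|\chi_\partial G(\zeta)\delta_x\|\le C|\Ima\zeta|^{-1}e^{-cL}$. By \eqref{eq:trunc},
\[
\E\|(f(H_L)-f(H_\omega))\delta_x\|+\E\|\chi_\partial f(H_\omega)\delta_x\|\le C\nu^{-1}e^{-cL},
\]
and likewise for $g$. Thus $\Phi(f\otimes g)$ equals $\E\langle\delta_0,f(H_L)v_Lg(H_L)v_L\delta_0\rangle$ up to $O(\nu^{10})$. By translation invariance, the latter is $L^{-d}\,\E\sum_{n,m}f(E_n)g(E_m)|v_{nm}|^2$. We have $v_{nn}=0$ because $\phi_n$ is real. For $n\ne m$, insert
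\[
1=\tfrac12\sum_{x,y}\big(\phi_n(x)\phi_m(y)-\phi_n(y)\phi_m(x)\big)^2
\]
and use translation invariance again.
\end{proof}

The weights $D_{nm}(y)^2$ are those of Minami's determinant. Indeed, \eqref{eq:minami} at $\zeta=i\nu$ and the Cauchy--Binet formula give
\begin{equation}\label{eq:minami2}
\E_{\omega_0,\omega_y}\Big\{\sum_{n\ne m,\ |E_n|,|E_m|\le2\nu}D_{nm}(y)^2\Big\}\le C\nu^2
\end{equation}
for all values of the other coupling constants.

\subsection{Localization estimates}
Let $|E|\le20\nu$ and $\Theta'\ge\Theta$. By \eqref{eq:wegner}, \eqref{eq:trunc}, \eqref{eq:diag}, and \eqref{eq:Gprob}, outside an event of probability $CL^de^{-c\Theta'}$ we have
\begin{equation}\label{eq:torusdecay}
|G_L(0,0;E)|\ge e^{-\Theta'},\qquad |G_L(0,y;E)|\le e^{3\Theta'-\mu|y|}\quad(y\in\Lambda).
\end{equation}
By translation invariance, the same holds with any other base point and the torus distance.

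Let $\cL$ be the event that the spectrum of $H_L$ is simple and that $|\phi_n(x)\phi_n(x')|\le\nu^{10}$ whenever $|E_n|\le20\nu$ and $\dist(x,x')\ge L/5$. A \emph{cut} is a pair of adjacent hyperplanes $\{x_1=k\}$, $\{x_1=k+1\}$ of the torus. It determines a first-coordinate function $X$, with $|X|\le L$, that jumps only across the cut.

\begin{lemma}\label{lem:loc}
For small $\nu$, $\Pp\{\cL^c\}\le\nu^{10}$. Suppose that $\cL$ holds and $|E_n|,|E_m|\le20\nu$. If the cut is at distance at least $L/5$ from a site $x$ with $|\phi_m(x)|\ge\nu$, then
\begin{equation}\label{eq:position}
v_{nm}=i(E_n-E_m)\langle\phi_n,X\phi_m\rangle+O(\nu^2).
\end{equation}
In particular $|v_{nm}|\le CL\nu$.
\end{lemma}

\begin{proof}
Fix all coupling constants except $\omega_0$. The integral of the measure $\sum_n\phi_n(0)^2\delta_{E_n}$ with respect to $d\omega_0$ is Lebesgue measure \cite{SW}. For all but finitely many $E$, an eigenvector with eigenvalue $E$ is a multiple of $u^E=G_L(\cdot,0;E)/G_L(0,0;E)$, a function that does not depend on $\omega_0$. Hence, for $|y|\ge L/5$,
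\[
\E\Big\{\sum_{|E_n|\le20\nu}\phi_n(0)^2\,\mathbf 1\{|\phi_n(y)|\ge\nu^{10}|\phi_n(0)|\}\Big\}
\le C\sup_{|E|\le20\nu}\Pp\{|u^E(y)|\ge\nu^{10}\}\le e^{-cL},
\]
by \eqref{eq:torusdecay} with $\Theta'=\mu L/100$. If $|\phi_n(0)\phi_n(y)|>\nu^{10}$ for one of these $n$, the sum on the left is at least $\nu^{20}$. Markov's inequality and a union bound give the first claim.

The operator $v_L-i[H_L,X]$ has norm $L$ and is supported on the cut, where $|\phi_m|\le\nu^9$. This gives \eqref{eq:position}. Since $\max|\phi_m|\ge L^{-d/2}$, a suitable cut always exists.
\end{proof}

\subsection{The two-level approximation}
Fix $y\in\Lambda$ with $|y|>2\ell$, and let $S=\{0,y\}$. We call the restriction of $\omega$ to $\Lambda\setminus S$ the \emph{background}. Let $B$ be the restriction of $H_L$ to $\Lambda\setminus S$; it is almost surely invertible. For $i\in S$, let $u_i$ be the function that equals $\delta_i$ on $S$ and satisfies $H_Lu_i=0$ off $S$. Put
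\[
\hat u_i=u_i/\|u_i\|,\qquad K_{ij}=\langle\hat u_i,H_L\hat u_j\rangle\quad(i,j\in S).
\]
The functions $u_i$ and the number $K_{0y}$ depend only on the background, and
\begin{equation}\label{eq:Kdiag}
K_{ii}=(\omega_i-a_i^L)/\|u_i\|^2,
\end{equation}
where $a_i^L$ depends only on the background. The background is \emph{good} if $\|B^{-1}\|\le M$ and, for both $i\in S$, the part of $u_i$ at distance more than $\ell$ from $i$ has norm at most $e^{-\mu\ell/2}$. In that case $1\le\|u_i\|\le CM$ and $\langle\hat u_0,\hat u_y\rangle=O(\eps)$.

\begin{lemma}\label{lem:two}
Let the background be good and let $\cL$ hold. Suppose that $H_L$ has two eigenvalues in $[-10\nu,10\nu]$, or that $\|K\|\le10\nu$. Then $H_L$ has exactly two eigenvalues $E_1,E_2$ in $[-M^2\nu,M^2\nu]$. They are within $O(\eps\nu)$ of the eigenvalues of $K$, and
\[
D_{12}(y)^2=\frac{1+O(\eps)}{\|u_0\|^2\|u_y\|^2},\qquad |v_{12}|=d_y|K_{0y}|+O(\eps\nu).
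\]
Here $0\le d_y\le2L$, and $d_y\ge|y_1|-3\ell$ if $|y|\le L/4$.
\end{lemma}

\begin{proof}
1. We have $H_L\hat u_j=\sum_{i\in S}\|u_i\|K_{ij}\delta_i$. If $\|K\|\le10\nu$, then $\|H_L\phi\|\le CM\nu\|\phi\|$ on the span of $\hat u_0,\hat u_y$. So under either hypothesis there are at least two eigenvalues in $[-M^2\nu,M^2\nu]$. If there were three, a nonzero combination $\phi$ of their eigenvectors would vanish on $S$. It would satisfy $\|B\phi\|\le M^2\nu\|\phi\|$, contradicting $\|B^{-1}\|\le M$.

\noindent
2. For $n=1,2$, put $P_{in}=\|u_i\|\phi_n(i)$ and $\tilde\phi_n=\sum_iP_{in}\hat u_i$. The difference $\phi_n-\tilde\phi_n$ vanishes on $S$, and $B(\phi_n-\tilde\phi_n)=E_n\phi_n$ off $S$. Hence $\|\phi_n-\tilde\phi_n\|\le M^3\nu$, and $P=U+O(\eps)$ for an orthogonal matrix $U$. This gives the formula for $D_{12}(y)$. Since $H_L\hat u_i$ is supported in $S$,
\[
(KP)_{in}=\langle H_L\hat u_i,\tilde\phi_n\rangle=\langle H_L\hat u_i,\phi_n\rangle=E_n\langle\hat u_i,\phi_n\rangle=E_n\big(P_{in}+O(\eps)\big).
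\]
Therefore $K=U\diag(E_1,E_2)U^{\rm T}+O(\eps\nu)$. The claim on the eigenvalues follows, as do $|E_n|\le11\nu$ and
\[
|(E_1-E_2)U_{01}U_{02}|=|K_{0y}|+O(\eps\nu).
\]

\noindent
3. Choose a cut at distance at least $L/5$ from both $0$ and $y$. If $|y|\le L/4$, take it at the boundary of $\Lambda$. We have $|\phi_2(i)|\ge c/M$ for some $i\in S$, so \eqref{eq:position} applies. Put $\bar X_i=\langle\hat u_i,X\hat u_i\rangle$. Since $\langle\hat u_0,X\hat u_y\rangle=O(\eps)$ and the columns of $U$ are orthogonal,
\[
\langle\phi_1,X\phi_2\rangle=U_{01}U_{02}(\bar X_0-\bar X_y)+O(\eps).
\]
The lemma follows with $d_y=|\bar X_0-\bar X_y|$.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $|y|>2\ell$. Outside an event of probability $e^{-c\Theta}$, the background is good and the following statements hold.
\begin{enumerate}
\item[(a)] If $\nu/M\le|K_{0y}|\le11\nu$, then $|T(0,y)-R|\le7\Theta$.
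\item[(b)] If $|y|\le L/4$, then $a_i^L=a_i+O(\eps)$ for $i\in S$, and $|K_{0y}|=(1+O(\eps))\tau_y+O(\nu^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $G_L=G_L(0)$. We may assume that $\omega\in\cG(R^3,\Theta)$, that $\|G_L\|,\|B^{-1}\|\le M$, and that $|G_L(i,x)|\le M^3e^{-\mu\dist(i,x)}$ for $i\in S$ and $x\in\Lambda$. By \eqref{eq:trunc}, $\|G_L\delta_i-G\delta_i\|\le\nu^{10}$ when $|i|\le L/4$.

Let $F$ be the $2\times2$ block of $G_L$ on $S$. Then
\[
u_j=\sum_{i\in S}(F^{-1})_{ij}\,G_L\delta_i,\qquad \langle u_i,H_Lu_j\rangle=(F^{-1})_{ij}.
\]
We have $\|F\|\le M$, and the Schur complement formula gives $\|F^{-1}\|\le CM$. Thus $|(F^{-1})_{0y}|=|G_L(0,y)|/|\det F|\le CM^5e^{-\mu|y|}$. It follows that $|u_i(x)|\le CM^8e^{-\mu\dist(i,x)}$, so the background is good. Moreover,
\[
|K_{0y}|=\frac{|G_L(0,y)|}{|\det F|\,\|u_0\|\,\|u_y\|}
\]
lies between $M^{-5}|G_L(0,y)|$ and $M^3|G_L(0,y)|$. This gives (a).

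If $|y|\le L/4$, then $F=\diag(G(0,0),G(y,y))+O(\eps)$, and $|G(i,i)|\ge1/M$. Hence $(F^{-1})_{ii}=1/G(i,i)+O(\eps)$ and $u_i=G\delta_i/G(i,i)+O(\eps)$. This gives (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
1. \emph{Upper bound.} Use \eqref{eq:torus} with $f=g$, where $0\le f\le1$, $f=1$ on $[-\nu,\nu]$, and $\supp f\subset[-2\nu,2\nu]$. The event $\cL^c$ contributes $O(L^d\nu^{10})$. Call $y$ \emph{active} if $|y|\le2\ell$, or the background is not good, or $\nu/M\le|K_{0y}|\le11\nu$. This property does not involve $\omega_0$ or $\omega_y$.

Suppose that $\cL$ holds and $|E_n|,|E_m|\le2\nu$, with $n\ne m$. Then $|v_{nm}|\le CL\nu$ by Lemma \ref{lem:loc}. If $y$ is not active, Lemma \ref{lem:two} gives $|K_{0y}|\le11\nu$, hence $|K_{0y}|<\nu/M$, and therefore $|v_{nm}|\le CL\nu/M$. By \eqref{eq:minami2},
\[
\Phi([-\nu,\nu]^2)\le C\nu^4L^2\sum_{y}\big(\Pp\{y\text{ active}\}+M^{-2}\big)+O(\nu^9).
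\]
Lemma \ref{lem:compare}(a) now gives \eqref{eq:redup}.

\noindent
2. \emph{Lower bound.} Take $0\le f\le1$ with $f=1$ on $[\frac32\nu,\frac{15}2\nu]$ and $\supp f\subset[\nu,8\nu]$, and put $g(E)=f(-E)$. All terms in \eqref{eq:torus} are nonnegative. We keep those with $|y_1|\ge\theta R$ and $|y|\le R/\theta$. By Lemma \ref{lem:compare}(b), with probability at least $\Pp\{\cA_y(\theta)\}-e^{-c\Theta}$ the background is good and satisfies
\[
|a_i^L-\alpha|\le\tfrac92\varrho\quad(i\in S),\qquad \theta\nu/2\le|K_{0y}|\le2\nu .
\]
Fix such a background. By \eqref{eq:Kdiag} and Lemma \ref{lem:dos}, the event
\[
K_{00}\in[4\nu,5\nu],\qquad K_{yy}\in[-5\nu,-4\nu]
\]
has conditional probability at least $\varrho^2\nu^2\|u_0\|^2\|u_y\|^2$. On it, $K$ has one eigenvalue in $[2\nu,7\nu]$ and one in $[-7\nu,-2\nu]$. If $\cL$ holds too, then by Lemma \ref{lem:two} the sum over $n\ne m$ in \eqref{eq:torus} is at least $c_\theta R^2\nu^2\|u_0\|^{-2}\|u_y\|^{-2}$. The norms cancel, so the term indexed by $y$ is at least
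\[
c_\theta R^2\nu^4\big(\Pp\{\cA_y(\theta)\}-e^{-c\Theta}\big)-O(\nu^{10}).
\]
Since $\Pp\{\cA_y(\theta)\}$ is invariant under permutations of the coordinates of $y$, we obtain \eqref{eq:redlow}.
\end{proof}

\section{The Green's function as a random metric}\label{sec:metric}

By \eqref{eq:G3}, $T$ satisfies the triangle inequality up to a small error. We show that it depends locally on $\omega$, that it has approximate geodesics, and that it is close to a norm. A prime marks quantities belonging to a second configuration $\omega'$.

\begin{lemma}\label{lem:local}
Let $\Theta$ be large. Suppose that $\omega$ satisfies \eqref{eq:G1} at the point $x$, that $\omega'$ satisfies it at the point $y$, and that $\omega=\omega'$ within distance $D$ of $x$. If $\mu D\ge T(x,y)+3\Theta$, then $T'(x,y)\le T(x,y)+1$.
\end{lemma}

\begin{proof}
We have $G(x,y)-G'(x,y)=\sum_wG(x,w)(\omega'_w-\omega_w)G'(w,y)$. The modulus of this sum is at most $Ce^{2\Theta-\mu D}\le Ce^{-\Theta}|G(x,y)|$.
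\end{proof}

\begin{lemma}\label{lem:geo}
Let $r$ be large, $\omega\in\cG(r,\Theta)$, and $(\log r)^{3/2}\le\Theta\le T(0,y)\le\sqrt r$. Then there is a map $\pi:[0,T(0,y)]\to\Lambda_{r/2}$, from $0$ to $y$, such that
\[
\big|T(\pi(t),\pi(t'))-|t-t'|\big|\le\Theta^2\quad\text{for all }t,t'.
\]
\end{lemma}

\begin{proof}
1. \emph{Midpoints.} Let $x,x'\in\Lambda_{r/2}$ with $T(x,x')\le7\sqrt r$. We claim that some $z$ satisfies
\begin{equation}\label{eq:mid}
\max\{T(x,z),T(z,x')\}\le\tfrac12T(x,x')+3\Theta .
\end{equation}
If $T(x,x')\le2\Theta$, take $z=x$. Otherwise the set $\Omega=\{w:T(x,w)\le\frac12T(x,x')\}$ contains $x$ but not $x'$. By \eqref{eq:G1}, it lies within distance $C\sqrt r$ of $x$. Green's identity reads
\[
G(x,x')=\langle G\delta_x,[H_\omega,\chi_\Omega]\,G\delta_{x'}\rangle .
\]
The right side is a sum of at most $e^\Theta$ terms $\pm G(x,w)G(z,x')$, where $w\sim z$ and exactly one of $w,z$ lies in $\Omega$. One of these terms satisfies $T(x,w)+T(z,x')\le T(x,x')+\Theta$. By \eqref{eq:G2} and \eqref{eq:G3}, both $T(x,w)$ and $T(x,z)$ are within $2\Theta$ of $\frac12T(x,x')$. This gives \eqref{eq:mid}.

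\noindent
2. \emph{Dyadic subdivision.} Use \eqref{eq:mid} to define $\pi$ at the multiples of $2^{-k}T(0,y)$, successively for $k\le k_0=\lceil\log_2T(0,y)\rceil$. Consecutive points of generation $k$ have $T\le2^{-k}T(0,y)+6\Theta$. By \eqref{eq:G1}, all points stay within $C\sqrt r\log r\le r/2$ of the origin. Extend $\pi$ as a step function. An interval between two dyadic times is a union of at most $2k_0$ dyadic intervals. Hence \eqref{eq:G3} gives
\[
T(\pi(t),\pi(t'))\le|t-t'|+C\Theta\log r .
\]
For $t\le t'$, the matching lower bound follows from this and
\[
T(0,y)\le T(0,\pi(t))+T(\pi(t),\pi(t'))+T(\pi(t'),y)+2\Theta .\qedhere
\]
\end{proof}

We use Talagrand's inequality \cite[section 4.1]{Tal} in the following form. Let $A$ and $B$ be events in a finite product of probability spaces. Suppose that for every $\omega\in B$ there is a nonnegative unit vector $(w_Q)$ such that $\sum_Qw_Q\mathbf 1\{\omega_Q\ne\omega'_Q\}\ge t$ for all $\omega'\in A$. Then $\Pp\{A\}\Pp\{B\}\le e^{-t^2/4}$.

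\begin{prop}\label{prop:shape}
There is a norm $\gamma$ on $\R^d$ such that, for every $\eta>0$ and $y\in\Z^d$,
\[
\Pp\{|T(0,y)-\gamma(y)|>\eta\gamma(y)\}\le C_\eta\exp(-c|y|^{1/100}).
\]
\end{prop}

\begin{proof}
1. \emph{The mean.} Let $g(y)=\E\{T(0,y)\}$. Lemma \ref{lem:lower}, applied along a path, and \eqref{eq:fm} give $\E\{T(0,y)^2\}\le C(1+|y|)^2$. By \eqref{eq:low2}, $g(x+y)\le g(x)+g(y)+C$. By Jensen's inequality, $g(y)\ge\mu|y|-C$. The function $g$ is even. The usual subadditivity argument gives a norm $\gamma$ with $g(y)=\gamma(y)+o(|y|)$.

\noindent
2. \emph{Dependence on the medium.} Let $m=|y|$ be large. In this proof put $\Theta=m^{1/100}$, $\cG=\cG(m^3,\Theta)$, and $h=\lceil\sqrt m\,\rceil$. For $\omega\in\cG$, \eqref{eq:crude} shows that Lemma \ref{lem:geo} applies and that $n=\lceil T(0,y)/h\rceil\le C\sqrt m\,\Theta$. Put $x_i=\pi(\min\{ih,T(0,y)\})$ for $0\le i\le n$. Then $T(x_i,x_{i+1})\le2h$ and $|x_i-x_{i+1}|\le3h/\mu$.

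Let $\omega'\in\cG$. If $\omega'=\omega$ on the cube $C_i$ of radius $3h/\mu$ about $x_i$, then $T'(x_i,x_{i+1})\le T(x_i,x_{i+1})+1$ by Lemma \ref{lem:local}. In any case $T'(x_i,x_{i+1})\le C\Theta h$. Tile $\Z^d$ by cubes $Q$ of side $h$, and let $w_Q$ be the number of $C_i$ that meet $Q$. By \eqref{eq:G3},
\begin{equation}\label{eq:certificate}
T'(0,y)\le T(0,y)+C\sqrt m\,\Theta^3+C\sqrt m\,\Theta\sum_Qw_Q\mathbf 1\{\omega\ne\omega'\text{ on }Q\}.
\end{equation}
If $C_i$ and $C_k$ meet the same tile, then $T(x_i,x_k)\le C\Theta h$, so $|i-k|\le C\Theta$. Thus $w_Q\le C\Theta$. Since $\sum_Qw_Q\le Cn$, we get $\|w\|_2\le Cm^{1/4}\Theta$.

\noindent
3. \emph{Concentration.} Treat each tile meeting $\Lambda_{m^3}$ as one coordinate, and all the other tiles together as one more. By \eqref{eq:certificate}, Talagrand's inequality applies to
\[
B=\cG\cap\{T(0,y)\le a\},\qquad A=\cG\cap\{T(0,y)\ge a+m^{4/5}\},
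\]
for any $a\in\R$, with $t=cm^{1/20}\Theta^{-2}=cm^{3/100}$. Together with \eqref{eq:Gprob}, this shows that $T(0,y)$ is within $m^{4/5}$ of a median, outside an event of probability $Ce^{-c\Theta}$. By the second moment bound of part 1, the median is within $Cm^{4/5}$ of $g(y)$.
\end{proof}

We now fix constants. Choose $C_\gamma$ with $\gamma(x)\le C_\gamma|x|$, and put
\begin{equation}\label{eq:delta}
\delta=\min\Big\{\frac1{200},\frac{\mu}{10C_\gamma}\Big\},\qquad\eta=\frac\delta{100}.
\end{equation}
For large $R$, let $\Theta=(\log R)^2$, as in \eqref{eq:scales}, and let $W=\Theta^{102}$. Let $\cG_R$ be the set of $\omega\in\cG(R^3,\Theta)$ such that
\begin{equation}\label{eq:shape}
|T(x,y)-\gamma(x-y)|\le\eta\gamma(x-y)+W\quad\text{for all }x,y\in\Lambda_{R^3}.
\end{equation}
For $|x-y|\le\Theta^{100}$ this condition follows from \eqref{eq:crude}. For the other pairs we use Proposition \ref{prop:shape}. Hence
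\begin{equation}\label{eq:GRprob}
\Pp\{\cG_R^c\}\le e^{-c\Theta}.
\end{equation}

\section{Level sets of the Green's function: Upper bound}\label{sec:upper}

The bound \eqref{eq:shape} only confines a level set to a shell of volume $O(\eta R^d)$. The following theorem is the main estimate of the paper.

\begin{theorem}\label{thm:level}
Assume {\rm[H1]}. There is a constant $C$ such that, for all large $R$,
\[
\sum_{|y|\le R^2}\Pp\{|T(0,y)-R|\le W\}\le R^{d-1}(\log R)^C .
\]
\end{theorem}

We say that $(\omega,y)$ is \emph{on the level} if $\omega\in\cG_R$ and $|T(0,y)-R|\le W$. In that case $|y|\le CR$. By \eqref{eq:GRprob}, it suffices to count such pairs.

\subsection{Tracks and their types}
Fix a finite set $\mathcal X$ of linear functionals $\xi$ with $|\xi(x)|\le\gamma(x)$ for all $x$, such that each $y$ satisfies $\xi(y)\ge(1-\eta)\gamma(y)$ for some $\xi\in\mathcal X$. Fix an integer $m_0$ such that every point of $\R^d$ is within $\gamma$-distance $\delta$ of $m_0^{-1}\Z^d$. Let $h$ be the least multiple of $m_0$ above $\Theta^{103}$, and let $n=\lfloor R/h\rfloor$. Note that $W\log R=o(h)$.

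Let $(\omega,y)$ be on the level, and put $h'=T(0,y)/n=h(1+o(1))$. A \emph{track} is a sequence $0=x_0,x_1,\dots,x_n=y$ with
\begin{equation}\label{eq:track}
T(x_k,x_{k'})\le|k-k'|h'+W\quad\text{for all }k,k'.
\end{equation}
Tracks exist by Lemma \ref{lem:geo}, and they lie in $\Lambda_{CR}$ by \eqref{eq:G1}. By \eqref{eq:shape},
\begin{equation}\label{eq:speed}
\gamma(x_{k+1}-x_k)\le(1+2\eta)h\le(1+\delta)h .
\end{equation}
An index $k\in[n/10,4n/5]$ is \emph{$\xi$-transversal} if
\begin{equation}\label{eq:cone}
\frac{\xi(x_{k'}-x_k)}{k'-k}\ge(1-\delta)h\quad\text{for all }k'\ne k .
\end{equation}

We next record the direction of the track at $x_k$ on all scales. Let $N$ and $c_0$ be constants, to be fixed in Lemma \ref{lem:types}. A \emph{type} $\ft$ consists of a functional $\xi\in\mathcal X$ and at most $N$ triples $(p_a,q_a,w_a)$, $a=1,2,\dots$, with the following properties:
\begin{itemize}
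\item $w_a\in m_0^{-1}\Z^d$, $\gamma(w_a)\le2$, and $\xi(w_a)\ge1/2$;
\item $p_a$ and $q_a$ are powers of $2$, with $\delta^{-2}\le p_a<q_a\le n/10$ and $q_a\le\delta^2p_{a+1}$;
\item $\prod_a(q_a/p_a)\ge c_0n$.
\end{itemize}
There are at most $C(\log R)^{2N}$ types. An index $k$ \emph{has type} $\ft$ if it is $\xi$-transversal and, for every $a$,
\begin{equation}\label{eq:type}
\gamma(x_{k+p}-x_k-ph\,w_a)\le2\delta ph\quad\text{for all integers }p\in[p_a,q_a].
\end{equation}

We need two facts about the averages $A_pf(k)=p^{-1}\sum_{i=0}^{p-1}f(k+i)$ of a function $f$ on $\Z$. The first is the maximal inequality
\[
\#\{k:\sup\nolimits_pA_p|f|(k)>\delta\}\le\|f\|_1/\delta .
\]
The second is Bourgain's variational inequality \cite{Bou,JKRW}:
\begin{equation}\label{eq:bourgain}
\|\mathcal Vf\|_{\ell^2}\le C\|f\|_{\ell^2},\qquad
\mathcal Vf(k):=\sup_{r_0<r_1<\dots<r_m}\Big(\sum_{i=1}^m|A_{r_i}f(k)-A_{r_{i-1}}f(k)|^3\Big)^{1/3}.
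\end{equation}
Applied to each coordinate, it holds for $\R^d$-valued $f$ with the norm $\gamma$.

\begin{lemma}\label{lem:types}
There are $N$ and $c_0>0$ such that the following holds for large $R$. For every track there is $\xi\in\mathcal X$ such that at least $n/3$ indices have a type with functional $\xi$.
\end{lemma}

\begin{proof}
1. Choose $\xi$ with $\xi(y)\ge(1-\eta)\gamma(y)$. By \eqref{eq:shape}, $\xi(y)\ge(1-3\eta)nh$. For $0\le k<n$ put
\[
f(k)=(x_{k+1}-x_k)/h,\qquad e(k)=1+2\eta-\xi(f(k)),
\]
and set both functions equal to zero for other $k$. By \eqref{eq:speed}, $e\ge0$, and $\sum_ke(k)\le5\eta n$. Apply the maximal inequality to $e$ and to its reflection. It shows that \eqref{eq:cone} fails for at most $10\eta n/\delta=n/10$ indices.

Since $\|f\|_{\ell^2}^2\le4n$, \eqref{eq:bourgain} gives a constant $C_0$ such that $\mathcal Vf(k)>C_0$ for at most $n/10$ indices. At least $n/3$ indices are therefore $\xi$-transversal and satisfy $\mathcal Vf(k)\le C_0$.

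\noindent
2. Fix such an index $k$. For $p\le n/10$ we have $A_pf(k)=(x_{k+p}-x_k)/(ph)$. Divide $\{1,\dots,\lfloor n/10\rfloor\}$ into consecutive intervals $[\alpha_a,\beta_a]$ as follows. A new interval starts at the first $p$ for which $A_pf(k)$ is at $\gamma$-distance more than $\delta$ from its value at the start of the current interval. There are at most $N:=1+(C_0/\delta)^3$ intervals.

Choose $w_a\in m_0^{-1}\Z^d$ within $\gamma$-distance $\delta$ of $A_{\alpha_a}f(k)$. By \eqref{eq:speed} and \eqref{eq:cone}, $\gamma(w_a)\le2$ and $\xi(w_a)\ge1/2$. Let $p_a$ be the least power of $2$ with $p_a\ge\alpha_a/\delta^2$, and let $q_a$ be the greatest power of $2$ with $q_a\le\beta_a$. Since $\alpha_{a+1}\le2\beta_a$,
\[
\prod_a\frac{q_a}{p_a}\ge\prod_a\frac{\delta^2\beta_a}{4\alpha_a}\ge\Big(\frac{\delta^2}8\Big)^N\lfloor n/10\rfloor\ge c_0n,
\]
where $c_0=(\delta^2/8)^N/20$. Discard the triples with $p_a\ge q_a$; this does not decrease the product. The remaining triples form a type, and $k$ has that type.
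\end{proof}

\subsection{Removing a slab}
Let $\xi\in\mathcal X$, $j\in\R$, and $u\in\Z^d$ with $\xi(u)\ge0$. Define
\begin{equation}\label{eq:surgery}
\omega^{j,u}_x=\begin{cases}\omega_x,&\xi(x)\le j,\\ \omega_{x+u},&\xi(x)>j.\end{cases}
\end{equation}
Thus the slab $j<\xi(x)\le j+\xi(u)$ is removed, and the medium beyond it is translated by $-u$. No coupling constant is used twice, so $\omega^{j,u}$ has the same law as $\omega$. Moreover,
\begin{equation}\label{eq:semigroup}
(\omega^{j,u})^{j,u'}=\omega^{j,u+u'}\quad\text{if }\xi(u),\xi(u')\ge0 .
\end{equation}

\begin{lemma}\label{lem:surgery}
Let $R$ be large and let $(\omega,y)$ be on the level. Let $k$ be a $\xi$-transversal index of a track, with $j-h<\xi(x_k)\le j$. Suppose that $\delta^{-2}\le p\le n/10$ and that $u\in\Z^d$ satisfies
\[
\xi(u)\ge0,\qquad\gamma(x_{k+p}-x_k-u)\le3\delta ph .
\]
If $\omega':=\omega^{j,u}$ belongs to $\cG_R$, then $T'(0,y-u)\le T(0,y)-ph/2$. In particular, $(\omega',y-u)$ is not on the level.
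\end{lemma}

\begin{proof}
Put $q=\lceil20\delta p\rceil$. Then $20/\delta\le q\le21\delta p$, and $0\le k-q<k+p+q\le n$. We keep the track up to $x_{k-q}$, translate it by $-u$ from $x_{k+p+q}$ on, and join the two parts.

\noindent
1. \emph{The retained parts stay away from the seam.} Let $i\ge q$. By \eqref{eq:cone},
\[
j-\xi(x_{k-i})\ge(1-\delta)ih\ge ih/2 .
\]
By \eqref{eq:speed}, $\xi(u)\le(1+4\delta)ph$. Using \eqref{eq:cone} again,
\[
\xi(x_{k+p+i}-u)-j\ge(1-\delta)(p+i)h-(1+4\delta)ph-h\ge ih/2 .
\]
Put $D_i=ih/(3C_\gamma)$. We conclude that $\omega'=\omega$ within distance $D_i$ of $x_{k-i}$, and that $\omega'=\omega_{\cdot+u}$ within distance $D_i$ of $x_{k+p+i}-u$.

\noindent
2. \emph{Their cost hardly changes.} Starting from $i=q$, pass repeatedly from $i$ to $i+\lfloor\delta i\rfloor$, stopping at the end of the track. This divides each retained part into at most $C\log R$ pieces. By \eqref{eq:track}, a piece that starts at $i$ has $T\le2\delta ih$. By \eqref{eq:delta}, $\mu D_i\ge2\delta ih+3\Theta$.

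Apply Lemma \ref{lem:local} to each piece. For the first part compare $\omega'$ with $\omega$, and for the second compare it with $\omega_{\cdot+u}$. The cost of a piece in $\omega'$ exceeds its cost in $\omega$ by at most $1$. By \eqref{eq:track} and \eqref{eq:G3},
\[
T'(0,x_{k-q})+T'(x_{k+p+q}-u,\,y-u)\le(n-p-2q)h'+CW\log R .
\]

\noindent
3. \emph{The junction is cheap.} By \eqref{eq:speed},
\[
\gamma(x_{k+p+q}-u-x_{k-q})\le2q(1+\delta)h+3\delta ph\le46\delta ph .
\]
By \eqref{eq:shape} for $\omega'$, the junction costs at most $50\delta ph+W$. Since $nh'=T(0,y)$, we obtain
\[
T'(0,y-u)\le T(0,y)-ph'+50\delta ph+CW\log R\le T(0,y)-ph/2 .
\]
Finally, $ph/2>2W$.
\end{proof}

\subsection{A chain of mutually exclusive events}

\begin{proof}[Proof of Theorem \ref{thm:level}]
1. Fix a type $\ft$, with functional $\xi$, and fix $j\in h\Z$. Let $\cE(y)=\cE(y,j,\ft)$ be the set of $\omega$ such that $(\omega,y)$ is on the level and some track has an index $k$ of type $\ft$ with $j-h<\xi(x_k)\le j$. Consider the set of translations
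\[
P=\Big\{h\sum_am_ap_aw_a:\ m_a\in\Z,\ 0\le m_a<q_a/p_a\Big\}.
\]
It is contained in $\Lambda_{CR}\subset\Z^d$, and $\xi\ge0$ on $P$.

Let $u$ and $u'$ come from different vectors $(m_a)$ and $(m'_a)$, and let $a$ be the largest index at which these differ. We may assume $m'_a>m_a$. Put $p=(m'_a-m_a)p_a$, so that $p\in[p_a,q_a]$. Then
\begin{equation}\label{eq:difference}
\gamma(u'-u-ph\,w_a)\le2h\sum_{b<a}q_b\le4\delta^2hp_a\le\delta ph .
\end{equation}
It follows that $\xi(u'-u)>0$. In particular $u\ne u'$, so $|P|\ge c_0n$.

\noindent
2. Fix $y_0\in\Z^d$. We claim that the events
\[
\{\omega:\ \omega^{j,u}\in\cE(y_0-u)\},\qquad u\in P,
\]
are pairwise disjoint. Suppose that two of them occur, and label them $u,u'$ as in part 1. Let $(x_i)$ and $k$ be the track and the index for the pair $(\omega^{j,u},y_0-u)$. By \eqref{eq:type} and \eqref{eq:difference},
\[
\gamma\big(x_{k+p}-x_k-(u'-u)\big)\le3\delta ph .
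\]
By \eqref{eq:semigroup}, applying the translation $u'-u$ to $\omega^{j,u}$ produces $\omega^{j,u'}$, which belongs to $\cG_R$. Lemma \ref{lem:surgery} shows that $(\omega^{j,u'},y_0-u')$ is not on the level. This is a contradiction.

Each $\omega^{j,u}$ has the law of $\omega$, so $\sum_{u\in P}\Pp\{\cE(y_0-u)\}\le1$. This sum vanishes unless $|y_0|\le CR$. Summing over $y_0$ gives
\begin{equation}\label{eq:onetype}
\sum_y\Pp\{\cE(y,j,\ft)\}\le CR^d/|P|\le ChR^{d-1}.
\end{equation}

\noindent
3. Let $(\omega,y)$ be on the level, and apply Lemma \ref{lem:types} to one of its tracks. By \eqref{eq:cone}, the values $\xi(x_k)$ at distinct $\xi$-transversal indices differ by more than $h/2$. They lie in $[0,2nh]$. Hence there are at least $n/6$ values $j\in h\Z\cap[0,2nh]$ such that $\omega\in\cE(y,j,\ft)$ for some type $\ft$. By \eqref{eq:onetype},
\[
\sum_y\Pp\{(\omega,y)\text{ is on the level}\}\le\frac6n\sum_{j}\sum_\ft\sum_y\Pp\{\cE(y,j,\ft)\}\le C(\log R)^{2N}hR^{d-1}.
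\]
Since $h\le2(\log R)^{206}$, the theorem follows from \eqref{eq:GRprob}.
\end{proof}

\section{Level sets of the Green's function: Lower bound}\label{sec:lower}

\begin{prop}\label{prop:lower}
Let $d\ge2$, and assume {\rm[H1]} and {\rm[H2]}. There is $\theta\in(0,1)$ such that, for small $\nu$,
\[
\sum_{\theta R\le|y|\le R/\theta}\Pp\{\cA_y(\theta)\}\ge\theta R^{d-1}.
\]
\end{prop}

The function $|G(0,\cdot)|$ must cross the level $\nu$ along a surface that surrounds the origin. We show that a surface cannot lie mostly where the medium is atypical. At a typical crossing, a small change of one coupling constant produces the event $\cA_y(\theta)$.

\begin{proof}
1. \emph{Good blocks.} Tile $\Z^d$ by cubes $Q_b$ of side $q$, indexed by $b\in\Z^d$. Let $Q_b^r$ be the union of the $Q_{b'}$ with $|b'-b|\le r$, and let $G_b^r$ be the inverse of the restriction of $H_\omega$ to $Q_b^r$. By \eqref{eq:fm}, \eqref{eq:wegner}, and \eqref{eq:trunc}, there are $c_1,c_2>0$ such that, for large $q$ and all $r\ge2$,
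\begin{equation}\label{eq:blocks}
\Pp\Big\{\max_{x\in Q_b^1}\|(G_b^r-G)\delta_x\|>e^{-c_1qr}\Big\}\le e^{-c_2qr}.
\end{equation}
Apply \eqref{eq:GRprob} with $R=q$, and apply the ergodic theorem with Lemma \ref{lem:dos}. They give a constant $C_1$ such that, with probability tending to $1$ as $q\to\infty$,
\begin{itemize}
\item each of the $3^d$ blocks in $Q_b^1$ contains a site $y$ with $|a_y-\alpha|\le\varrho$;
\item $|G(x,y)|\ge e^{-C_1q}$ and $\|G\delta_x\|\le e^q$ for all $x,y\in Q_b^1$.
\end{itemize}
Fix $r_0\ge2$ with $c_1r_0\ge2C_1+1$. Let $B_{r_0}(b)$ be the event that at least one of the following conditions fails:
\begin{itemize}
\item the two statements above hold for $G_b^{r_0}$ in place of $G$, also in the definition of $a_y$, with the constants $2\varrho$, $\frac12e^{-C_1q}$, and $2e^q$;
\item $\rho\ge1/\Gamma$ on $[\omega_x-1/\Gamma,\omega_x+1/\Gamma]$ for every $x\in Q_b^1$.
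\end{itemize}
For $r>r_0$, let $B_r(b)$ be the event that $\|(G_b^r-G_b^{r-1})\delta_x\|>2e^{-c_1q(r-1)}$ for some $x\in Q_b^1$. For $r<r_0$, let $B_r(b)$ be empty. The event $B_r(b)$ depends only on $\omega$ in $Q_b^r$.

Almost surely $\rho$ is continuous and positive at each $\omega_x$. We may therefore choose first $q$ and then $\Gamma$ so large that $\Pp\{B_r(b)\}\le\delta_0^r$ for all $r$, where $\delta_0$ is the constant of Lemma \ref{lem:perc}. Call $b$ \emph{good} if none of the $B_r(b)$ occurs. By \eqref{eq:blocks}, $G_b^r\delta_x\to G\delta_x$ almost surely. For good $b$ we thus have $\|(G-G_b^{r_0})\delta_x\|\le4e^{-(2C_1+1)q}$ for $x\in Q_b^1$. After enlarging $\Gamma$, it follows that each block in $Q_b^1$ contains a site with $|a_y-\alpha|\le3\varrho$, and that for all $x,y\in Q_b^1$,
\begin{equation}\label{eq:good}
\begin{gathered}
|G(x,y)|\ge1/\Gamma,\qquad |G(y,y)|\ge1/\Gamma,\qquad \|G\delta_x\|,\|G\delta_y\|\le\Gamma,\\
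\rho\ge1/\Gamma\ \text{ on }[\omega_x-1/\Gamma,\omega_x+1/\Gamma].
\end{gathered}
\end{equation}
Enlarging $\Gamma$ once more, the event
\[
\mathcal O=\{|a_0-\alpha|\le3\varrho,\ |G(0,0)|\ge1/\Gamma,\ \|G\delta_0\|\le\Gamma\}
\]
has positive probability. The constants $q$ and $\Gamma$ do not depend on $\nu$.

\noindent
2. \emph{Many crossings.} Put $\nu'=\nu/(2C_H^2)$. Let $y_b$ be the first site of $Q_b$, in lexicographic order, with $|a_y-\alpha|\le3\varrho$. If there is none, let $y_b$ be the first site of $Q_b$. Color $b$ black if $|G(0,y_b)|\ge\nu'$, and white otherwise. On $\cG_R$, all $b$ with $|b|\le c_3R$ are black and all $b$ with $|b|\ge C_3R$ are white, for suitable constants $c_3,C_3>0$.

Consider a plane in which $b_3,\dots,b_d$ are fixed and have modulus at most $c_3R$. There are at least $cR^{d-2}$ such planes. In each, take the black nearest-neighbor cluster of the center. The edges that join it to the unbounded component of its complement are dual to a circuit surrounding the cluster. Their black endpoints form a $*$-connected set of diameter at least $c_3R$, and each of these endpoints has a white neighbor.

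Apply Lemma \ref{lem:perc} at every point of $\Lambda_{C_3R}$. With probability tending to $1$, each of these $*$-connected sets contains at least $cR$ good blocks. So there are at least $cR^{d-1}$ good black blocks $b$ with a white neighbor $b'$. They satisfy $c_3R-1\le|b|\le C_3R$.

For distinct nonzero sites $x,y$, let $\cC_{xy}$ be the event that $\mathcal O$ and \eqref{eq:good} hold, that $|a_y-\alpha|\le3\varrho$, and that
\[
|G(0,x)|\ge\nu'>|G(0,y)| .
\]
Taking $x=y_b$ and $y=y_{b'}$, we have shown that
\begin{equation}\label{eq:crossings}
\sum_{cR\le|y|\le CR}\ \sum_{0<|x-y|\le2q}\Pp\{\cC_{xy}\}\ge cR^{d-1}.
\end{equation}

\noindent
3. \emph{Variation of one coupling constant.} It remains to prove that $\Pp\{\cC_{xy}\}\le C\,\Pp\{\cA_y(\theta)\}$ for some $\theta>0$. Fix all coupling constants except $\omega_x$, and suppose that some value of $\omega_x$ gives $\cC_{xy}$. Let $G$ refer to this value, and put $\kappa=\nu'/|G(0,x)|\le1$. By \eqref{eq:rankone}, changing $\omega_x$ by $t$ gives
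\[
G^t(0,y)=G(0,y)-\lambda\,G(0,x)G(x,y),\qquad\lambda=\frac t{1+tG(x,x)} .
\]
Suppose that $\cC_{xy}$ also holds at $\omega_x+t\in\supp\rho$. Then $|G^t(0,y)-G(0,y)|\le2\nu'$, so $|\lambda|\le2\Gamma\kappa$. Since $|1+tG(x,x)|\le C$, we get $|t|\le C\kappa$. The conditional probability of $\cC_{xy}$ is therefore at most $C\kappa$.

Now let $c_4\kappa/2\le|t|\le c_4\kappa$, where $c_4>0$ is small in terms of $\Gamma$ and $\varrho$. Choose the sign of $t$ so that the two terms in $G^t(0,y)$ do not have opposite signs. Then
\[
\frac{c_4\nu'}{4\Gamma}\le|G^t(0,y)|\le2\nu' .
\]
By \eqref{eq:rankone}, the vectors $G\delta_0$ and $G\delta_y$ change by at most $2c_4\Gamma^2$ in norm. Hence their norms remain in $[1/C_H,2\Gamma]$, and $a_0$ and $a_y$ change by at most $\varrho$. So $\cA_y(\theta)$ holds for a fixed $\theta>0$. By \eqref{eq:good}, these values of $\omega_x$ have probability at least $c_4\kappa/(2\Gamma)$.

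This proves $\Pp\{\cC_{xy}\}\le C\,\Pp\{\cA_y(\theta)\}$. Decreasing $\theta$ only enlarges $\cA_y(\theta)$, so the proposition follows from \eqref{eq:crossings}.
\end{proof}

\section{Conclusion of the proof of Theorem \ref{thm:main} on the conductivity}\label{sec:conclusion}

Since $7\Theta\le W$, Theorem \ref{thm:level} gives $\cN(R)\le R^{d-1}(\log R)^C$. Recall that $L\le2R\log R$. By \eqref{eq:redup}, the part of the integral in \eqref{eq:kubo} with $\nu/2<E-E'\le\nu$ is at most
\[
\frac2\nu\,\Phi([-\nu,\nu]^2)\le C\nu^3R^{d+1}(\log R)^C .
\]
Apply this with $2^{-k}\nu$ in place of $\nu$, and sum over $k\ge0$. After increasing the exponent $C$, we obtain part (i).

For part (ii), Proposition \ref{prop:lower} and \eqref{eq:redlow} give, for all small $\nu$,
\[
\overline\sigma(16\nu)\ge\frac\pi{(16\nu)^2}\,\Phi([\nu,8\nu]\times[-8\nu,-\nu])\ge c\,\nu^2R^{d+1}.
\]
This completes the proof of Theorem \ref{thm:main}.\qed

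\section{Appendix: A percolation estimate}\label{sec:perc}

The following lemma is a Peierls argument of a kind that is standard for Boolean models. A subset of $\Z^d$ is \emph{$*$-connected} if it is connected when sites at maximum-norm distance $1$ are considered adjacent.

\begin{lemma}\label{lem:perc}
There is $\delta_0=\delta_0(d)>0$ with the following property. Let $B_r(b)$, for $b\in\Z^d$ and $r\ge1$, be events with $\Pp\{B_r(b)\}\le\delta_0^r$. Assume that any family of them with pairwise disjoint cubes $b+\Lambda_r$ is independent. Call $b$ good if no $B_r(b)$ occurs. Then for each $b_0\in\Z^d$ and $n\ge1$, with probability at least $1-Ce^{-n}$, every finite $*$-connected set that contains $b_0$ and has diameter at least $n$ contains at least $n/20$ good sites.
\end{lemma}

\begin{proof}
Suppose that such a set has fewer than $n/20$ good sites. For each of its other sites $b$, choose $r$ such that $B_r(b)$ occurs. Select greedily, in order of decreasing radius, a family of disjoint cubes $b+\Lambda_r$. The doubled cubes $b+\Lambda_{2r}$ then cover all the sites that are not good. Regard each good site as a cube of radius $0$.

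Follow a path in the set from $b_0$ to a site at distance at least $n/2$, record the covering cubes that it visits, and erase loops. We obtain distinct cubes with centers $b_1,\dots,b_k$ and radii $r_1,\dots,r_k$ such that
\[
|b_1-b_0|\le2r_1,\qquad|b_{i+1}-b_i|\le2r_i+2r_{i+1}+1,\qquad\sum_i(4r_i+1)\ge n/2 .
\]
Put $m=\sum_ir_i$. Fewer than $n/20$ of the radii vanish, so $m\ge n/20$ and $k\le2m$. For given $m$, there are at most $2^{3m+1}$ sequences of radii. For each of them, there are at most $C^m$ sequences of centers. The events $B_{r_i}(b_i)$ with $r_i>0$ are independent, so they all occur with probability at most $\delta_0^m$. The total probability is at most $\sum_{m\ge n/20}(C\delta_0)^m\le Ce^{-n}$ when $\delta_0$ is small.
\end{proof}

\end{document}
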